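\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[authoryear,round]{natbib}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf Local optimality forces the regular simplex in cap covering and Gaussian signal design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spreading a given number of unit vectors as evenly as possible is a basic task in signal design, discrete geometry and simultaneous inference. The usual criteria are not concave, so knowing the best configuration does not rule out other local optima. In this paper we rule them out for $n\le d+1$ vectors in $\R^d$. If congruent caps locally maximize the area they cover on the sphere, then they do not overlap, or they cover the sphere, or their centers form a regular simplex. For the probability of correct decoding in Gaussian noise, at every signal-to-noise ratio, and for the mean width, the regular simplex is the only local maximum. The same conclusions hold for any number of vectors lying in a proper subspace. The spherical simplex conjecture follows, in all dimensions and for all radii. The proofs replace the ball by a cylinder that has the same sections with two given hyperplanes, and then apply a second-order equality case of the Pr\'ekopa--Leindler inequality.
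\end{abstract}

\section{Introduction}\label{sec:intro}
The quality of a configuration of unit vectors $u_1,\dots,u_n$ in $\R^d$ is often measured through the largest projection $\max_i\ip{X}{u_i}$ of a rotation invariant random vector $X$. When $X$ is Gaussian, the mean of this maximum is proportional to the mean width of the convex hull of the $u_i$. Its exponential moments give the probability of correct decoding for signals of equal energy, and its quantiles are the critical values of one-sided simultaneous tests. When $X$ is uniform on the sphere, its tail probabilities are the normalized areas covered by $n$ congruent caps. For $n\le d+1$ the natural candidate in each problem is the regular simplex centered at the origin (see \citealt{BKT} and \citealt{Litvak} for the history).

In the Gaussian setting, \citet{Balakrishnan} showed that the regular simplex is a locally optimal signal set. Its global optimality, known as the weak simplex conjecture, was established by \citet{MulgundA}, and \citet{MulgundB} proved that it gives the stochastically largest Gaussian maximum. By conditioning on the scale, the latter result extends to Gaussian scale mixtures, such as the symmetric Laplace and Student distributions.

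The uniform distribution on the sphere is not such a mixture. On the contrary, every rotation invariant law is a scale mixture of uniform ones, so that the statement for caps is the strongest of the family. We call it the spherical simplex conjecture. For four caps in $\R^3$ it follows from the moment theorem of \citet{FT}; see also \citet{LS}. The higher-dimensional problem is discussed by \citet{BKT}, and it is still stated as a conjecture by \citet[Conjecture 2.1]{JKW}.

A further question concerns the other local optima. The criteria above are not concave, and an inequality between optimal values does not say whether an inferior configuration can resist every small perturbation. Neither does it say whether a locally optimal set of many signals can leave a dimension unused. Unlike inequalities, the answers do not pass to mixtures, and they have to be obtained for each criterion separately.

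In this paper we answer these questions for caps and for a class of Gaussian criteria that includes decoding and mean width. We show that (i) for $n\le d+1$ every local optimum is global, and is a regular simplex apart from packings and coverings; (ii) for $d+1$ distinct vectors that span $\R^d$, the first-order conditions alone give the same conclusion; and (iii) for $n\ge d+1$, a local optimum other than a packing uses all $d$ dimensions. The first statement contains the spherical simplex conjecture. We also obtain a symmetry theorem for caps of unequal radii.

The closest earlier argument is that of \citet{MulgundB}. We take from it the idea of combining the first-order conditions at an optimizer with log-concavity in the offsets of the facets. That proof uses induction on $n$ and a differential inequality in the threshold to bound the optimal value. Ours works at a single threshold and determines the configuration itself. Its main step identifies each $2\times2$ principal block of the matrix of first-order conditions with the Hessian of an auxiliary log-concave function.

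Section \ref{sec:problem} sets up the covering problem and Section \ref{sec:method} develops the method. Section \ref{sec:caps} gives the results for caps, Section \ref{sec:gauss} treats the Gaussian criteria, and Section \ref{sec:con} concludes. The proofs for Sections \ref{sec:method} and \ref{sec:caps} are in Appendix A, and the proof for Section \ref{sec:gauss} is in Appendix B.

\section{The covering problem}\label{sec:problem}
Let $d\ge3$ and $n\ge2$. We denote by $B$ the open unit ball of $\R^d$, by $S$ its boundary, and by $\HH^m$ the $m$-dimensional Hausdorff measure. A configuration is a vector $u=(u_1,\dots,u_n)\in S^n$, and we write $\rho_{ik}=\ip{u_i}{u_k}$. It is a \emph{regular simplex} if $\rho_{ik}=-1/(n-1)$ for all $i\ne k$. In that case $\sum_iu_i=0$ and the $u_i$ span a subspace of dimension $n-1$.

Given heights $t_i\in(0,1)$, the $i$-th cap is $\{x\in S:\ip{x}{u_i}\ge t_i\}$. Put
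\begin{equation}
H_i=\{x:\ip{x}{u_i}=t_i\},\qquad K=\{x:\ip{x}{u_i}\le t_i\ \text{for all } i\},\qquad F_i=K\cap H_i .
\end{equation}
The uncovered area is
\begin{equation}
A(u)=\HH^{d-1}(S\cap K).
\end{equation}
We call $u$ \emph{locally optimal} if it is a local minimum of $A$ on $S^n$, not necessarily a strict one. The caps form a \emph{packing} if their interiors are disjoint, and a \emph{covering} if $A(u)=0$. Packings and coverings are clearly global minima.

Our results concern configurations satisfying the following condition:
\begin{equation}\tag{R}\label{R}
n\le d+1,\quad\text{or the vectors } u_1,\dots,u_n \text{ do not span } \R^d .
\end{equation}
We say that $u$ is in \emph{general position} if the $u_i$ are distinct and any three of the vectors $(u_i,t_i)\in\R^{d+1}$ are linearly independent. This is an open condition. When the heights are equal it only requires distinct centers, because three points of a sphere are never collinear.

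\section{Methodology}\label{sec:method}
For a configuration in general position, define the symmetric $n\times n$ matrix $M$ by
\begin{equation}\label{eq:M}
M_{ik}=\frac{\HH^{d-2}(F_i\cap F_k\cap B)}{\sqrt{1-\rho_{ik}^2}}\quad(i\ne k),\qquad M_{ii}=-\sum_{k\ne i}M_{ik}\rho_{ik},
\end{equation}
with $M_{ik}=0$ if $u_k=-u_i$. This matrix describes the first variation of $A$. Formula \eqref{eq:dA} below is of Schl\"afli type \citep{Csikos}, and its Gaussian counterpart goes back to \citet{Plackett}. Using a spare dimension to obtain semidefiniteness is a familiar device in low-rank optimization \citep{BM}.

\begin{proposition}\label{prop:var}
On the configurations in general position, $M$ is continuous, and along every $C^1$ path
\begin{equation}\label{eq:dA}
\dot A=\sum_{i<k}M_{ik}\,\dot\rho_{ik}.
\end{equation}
Such a configuration is a critical point of $A$ if and only if
\begin{equation}\label{eq:crit}
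\sum_{k=1}^nM_{ik}u_k=0,\qquad i=1,\dots,n .
\end{equation}
Moreover, $M$ is positive semidefinite in each of the following cases: (i) $u$ is critical, spans $\R^d$, and $n\le d+1$; (ii) $u$ is locally optimal and does not span $\R^d$.
\end{proposition}

We shall confront this semidefiniteness with the theorem of \citet{Prekopa}: integrating a log-concave function over some of its variables gives a log-concave function of the others. We also need to know what happens when the resulting function is constant to second order. The next proposition says that the mass then moves by an infinitesimal translation. It is a differential version of the stability results of \citet{FMP} and \citet{BB}, and we prove it directly by the quantile argument of \citet{HM}.

\begin{proposition}\label{prop:rigid}
Let $h(\varepsilon,x)$ be log-concave on $(-\varepsilon_0,\varepsilon_0)\times\R^m$. Suppose that $g(\varepsilon)=\int h(\varepsilon,x)\,dx$ is positive and finite, and that $g(\varepsilon)=g(0)+o(\varepsilon^2)$. Let $\mu$ be a finite signed measure on the closed support of $h(0,\cdot)$, with total mass zero and finite first moment. Assume that, for a dense set of unit vectors $\theta$, the function
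\[
F_\theta(\varepsilon,s)=\int_{\ip{x}{\theta}\le s}h(\varepsilon,x)\,dx
\]
has a jointly continuous derivative in $\varepsilon$, with $\partial_\varepsilon F_\theta(0,s)=\mu\{x:\ip{x}{\theta}\le s\}$. Then there is $\zeta\in\R^m$ such that $\mu=-\partial_\zeta h(0,\cdot)$ in the sense of distributions.
\end{proposition}

\subsection{The cylinder through two caps}\label{sub:cyl}
Suppose that $t_i=t_j$ for some $i\ne j$, and set
\begin{equation}\label{eq:e}
e=\frac{u_i-u_j}{1-\rho_{ij}},\qquad\text{so that}\qquad \ip{e}{u_i}=1,\quad\ip{e}{u_j}=-1 .
\end{equation}
The reflection in $e^\perp$ exchanges the discs $B\cap H_i$ and $B\cap H_j$, and it moves every point parallel to $e$. Hence the two discs are sections of one open convex cylinder,
\begin{equation}\label{eq:Z}
Z=(B\cap H_i)+\R e=(B\cap H_j)+\R e .
\end{equation}
Let $K(a,b)$ be obtained from $K$ by replacing $t_i$ with $t_i+a$ and $t_j$ with $t_j+b$, and let $\Phi(a,b)$ be the volume of $Z\cap K(a,b)$. We show in Appendix A that, at a critical configuration,
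\begin{equation}\label{eq:hess}
\nabla^2\Phi(0,0)=\begin{pmatrix}M_{ii}&M_{ij}\\M_{ij}&M_{jj}\end{pmatrix}.
\end{equation}
With the ball in place of the cylinder, negative terms would be added to the diagonal, and the next step would fail. Since $\Phi$ is log-concave, its Hessian is nonpositive in the direction orthogonal to its gradient. If $M$ is positive semidefinite, it must vanish in that direction, and Proposition \ref{prop:rigid} gives the following result.

\begin{proposition}\label{prop:exch}
Let $u$ be a critical configuration in general position that satisfies \eqref{R}. Suppose that $A(u)>0$ and that $M$ is positive semidefinite. If $i\ne j$, $t_i=t_j$ and $M_{ij}>0$, then the $i$-th and $j$-th columns of $M$ are equal, and
\[
\rho_{ik}=\rho_{jk}\qquad\text{for every } k\notin\{i,j\}\text{ with } M_{ik}>0 .
\]
\end{proposition}

\section{Locally and globally optimal arrangements}\label{sec:caps}
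Applying Proposition \ref{prop:exch} to all pairs with $M_{ij}>0$ leads to our first main result.

\begin{theorem}\label{thm:caps}
Let $d\ge3$, $n\ge2$ and $t_1=\dots=t_n=t\in(0,1)$. Every locally optimal configuration satisfying \eqref{R} is a packing, a covering or a regular simplex. The same holds for every critical configuration of $d+1$ distinct vectors that span $\R^d$.
\end{theorem}

The number of caps is unrestricted when the centers do not span $\R^d$. Such caps never cover the sphere, and their centers cannot form a regular simplex if $n\ge d+1$. Thus, for every $n\ge d+1$, a locally optimal configuration that is not a packing spans $\R^d$.

For unequal radii, a nondegenerate critical configuration inherits all the symmetries of the list of radii.

\begin{proposition}\label{prop:unequal}
Let $n=d+1$ and $t_1,\dots,t_n\in(0,1)$. Let $u$ be a critical configuration whose convex hull contains the origin in its interior. Suppose that $A(u)>0$ and that $F_k\cap F_l$ meets $B$ for some $k\ne l$. Whenever $t_i=t_j$ with $i\neq j$, the reflection that exchanges $u_i$ and $u_j$ fixes all the other centers.
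\end{proposition}

\subsection{The spherical simplex conjecture}\label{sub:global}
Since a global optimum exists by compactness, Theorem \ref{thm:caps} also identifies the optimal value.

\begin{proposition}\label{prop:global}
Let $d\ge3$ and $2\le n\le d+1$, and let $u^*\in S^n$ be a regular simplex.
\begin{enumerate}
\item[(i)] For equal heights, $A(u)\ge A(u^*)$ for all $u\in S^n$, and every local minimum of $A$ is global. If $u^*$ is neither a packing nor a covering, equality holds only for regular simplices.
\item[(ii)] For every rotation invariant random vector $X$ in $\R^d$, every $u\in S^n$ and every $s\in\R$,
\[
\Pr\Big(\max_i\ip{X}{u_i}\le s\Big)\ \ge\ \Pr\Big(\max_i\ip{X}{u_i^*}\le s\Big).
\]
\end{enumerate}
\end{proposition}

By (ii), the regular simplex maximizes every quantile of the largest projection. The Gaussian case is the inequality of \citet{MulgundB}. As another consequence, let the noise have density $f(|x|)$ with $f$ nonincreasing. The probability of correctly decoding the equiprobable signals $\lambda u_i$, $\lambda>0$, is $n^{-1}\int\max_if(|x-\lambda u_i|)\,dx$. On each sphere about the origin the integrand is a nondecreasing function of $\max_i\ip{x}{u_i}$. The regular simplex is therefore optimal under every noise of this form.

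\section{Analysis of the Gaussian criteria}\label{sec:gauss}
In this section $d\ge2$ and $X$ is standard Gaussian in $\R^d$. Let $\psi:\R\to\R$ have a positive, log-concave derivative, and consider
\begin{equation}\label{eq:Psi}
\Psi(u)=\mathbb{E}\,\psi\Big(\max_i\ip{X}{u_i}\Big).
\end{equation}
For $\psi(s)=s$, this is a constant multiple of the mean width of the convex hull of $u$. For $\psi(s)=e^{\lambda s}$ with $\lambda>0$, the quantity $n^{-1}e^{-\lambda^2/2}\Psi(u)$ is the probability that maximum likelihood correctly decodes the signals $\lambda u_i$ in standard Gaussian noise.

A local maximum of $\Psi$ need not, a priori, be locally optimal for caps of any one radius, so Theorem \ref{thm:caps} does not apply. The construction of Section \ref{sub:cyl} can nevertheless be repeated, with the threshold treated as an additional coordinate.

\begin{theorem}\label{thm:gauss}
Let $d\ge2$ and $n\ge2$. Every local maximum of $\Psi$ on $S^n$ that satisfies \eqref{R} is a regular simplex. So is every critical configuration of $d+1$ distinct vectors that span $\R^d$.
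\end{theorem}

Three consequences are worth noting. First, $\Psi$ depends only on the correlation matrix $(\rho_{ik})$. Taking $d=n$ shows that it has exactly one local maximum on the set of $n\times n$ correlation matrices. Second, for $n\ge d+1$ every local maximum spans $\R^d$. The best decoding probability for $n$ signals of a given common energy is therefore strictly increasing in the dimension up to $d=n-1$. Third, for $\psi(s)=s$, criticality means that each $u_i$ points towards the centroid of its Voronoi cell in $S$. Hence the regular simplex gives the only centroidal Voronoi tessellation of $S$ with $d+1$ distinct generators that span $\R^d$.

\section{Conclusions}\label{sec:con}
For at most $d+1$ vectors, covering by congruent caps, Gaussian decoding and mean width have no local optima other than the global ones. The reason is the same in each case. Optimality makes the matrix $M$ positive semidefinite, log-concavity forces its relevant $2\times2$ blocks to be singular, and each singular block produces a reflection symmetry.

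The argument does not classify spanning configurations with $n\ge d+2$, for which $M$ need not be semidefinite. In particular, it does not decide whether the cross-polytope is optimal for $2d$ caps of every radius. For unequal radii it gives symmetry, but we have not proved that the optimal arrangement is unique.

\begin{thebibliography}{99}
\bibitem[Balakrishnan(1961)]{Balakrishnan} Balakrishnan, A. V. (1961), `A contribution to the sphere-packing problem of communication theory', \emph{J. Math. Anal. Appl.} 3, 485--506.
\bibitem[Balitskiy et al.(2017)]{BKT} Balitskiy, A., Karasev, R. and Tsigler, A. (2017), `Optimality of codes with respect to error probability in Gaussian noise', arXiv:1701.07986.
\bibitem[Ball and B\"or\"oczky(2010)]{BB} Ball, K. M. and B\"or\"oczky, K. J. (2010), `Stability of the Pr\'ekopa--Leindler inequality', \emph{Mathematika} 56, 339--356.
\bibitem[Burer and Monteiro(2003)]{BM} Burer, S. and Monteiro, R. D. C. (2003), `A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization', \emph{Math. Program.} 95, 329--357.
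\bibitem[Csik\'os(2006)]{Csikos} Csik\'os, B. (2006), `A Schl\"afli-type formula for polytopes with curved faces and its application to the Kneser--Poulsen conjecture', \emph{Monatsh. Math.} 147, 273--292.
\bibitem[Fejes T\'oth(1953)]{FT} Fejes T\'oth, L. (1953), \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer.
\bibitem[Figalli et al.(2009)]{FMP} Figalli, A., Maggi, F. and Pratelli, A. (2009), `A refined Brunn--Minkowski inequality for convex sets', \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26, 2511--2519.
\bibitem[Henstock and Macbeath(1953)]{HM} Henstock, R. and Macbeath, A. M. (1953), `On the measure of sum-sets. I', \emph{Proc. London Math. Soc.} (3) 3, 182--194.
\bibitem[Jin et al.(2026)]{JKW} Jin, J., Ke, Z. T. and Wang, J. (2026), `Applications of Royen's Gaussian correlation inequality in high-dimensional testing', arXiv:2610.15188.
\bibitem[Landau and Slepian(1966)]{LS} Landau, H. J. and Slepian, D. (1966), `On the optimality of the regular simplex code', \emph{Bell System Tech. J.} 45, 1247--1272.
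\bibitem[Litvak(2018)]{Litvak} Litvak, A. E. (2018), `Around the simplex mean width conjecture', in \emph{Analytic Aspects of Convexity}, Springer, 73--84.
\bibitem[Mulgund(2026a)]{MulgundA} Mulgund, A. (2026a), `Stochastic domination of Gaussian maxima: a resolution of the weak simplex conjecture', arXiv:2607.14087.
\bibitem[Mulgund(2026b)]{MulgundB} Mulgund, A. (2026b), `Stochastic domination of Gaussian maxima by the regular simplex', arXiv:2609.28452.
\bibitem[Plackett(1954)]{Plackett} Plackett, R. L. (1954), `A reduction formula for normal multivariate integrals', \emph{Biometrika} 41, 351--360.
\bibitem[Pr\'ekopa(1973)]{Prekopa} Pr\'ekopa, A. (1973), `On logarithmic concave measures and functions', \emph{Acta Sci. Math. (Szeged)} 34, 335--343.
\end{thebibliography}

\clearpage
\section*{Appendix A}

\noindent\textbf{Proof of Proposition \ref{prop:var}}

In general position, no third hyperplane contains a nonempty flat $H_i\cap H_k$. Dominated convergence then shows that $M_{ik}$ is continuous in the centers and the heights when $u_k\ne-u_i$. Near an antipodal pair the flat misses $B$, so that $M_{ik}=0$ there.

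Along a $C^1$ path, the boundary of the $i$-th cap moves at $x$ with outward normal speed $\ip{\dot u_i}{x}/\sqrt{1-t_i^2}$. The boundaries of two different caps meet in a set of $\HH^{d-2}$-measure zero. For $x\in S\cap H_i$, write $x=t_iu_i+\sqrt{1-t_i^2}\,\nu_i(x)$, where $\nu_i$ is the outer normal of $B\cap H_i$ within $H_i$. Since $\dot u_i\perp u_i$,
\[
\dot A=-\sum_i\int_{F_i\cap S}\ip{\dot u_i}{\nu_i}\,d\HH^{d-2}.
\]
The outer normal of the convex set $F_i\cap B\subset H_i$ integrates to zero over its boundary. On $F_i\cap F_k\cap B$ this normal equals $(u_k-\rho_{ik}u_i)/\sqrt{1-\rho_{ik}^2}$. Hence the gradient of $A$ with respect to $u_i\in S$ is
\begin{equation}\label{eq:grad}
-\int_{F_i\cap S}\nu_i\,d\HH^{d-2}=\sum_{k\ne i}M_{ik}(u_k-\rho_{ik}u_i)=\sum_{k=1}^nM_{ik}u_k .
\end{equation}
This proves \eqref{eq:dA} and \eqref{eq:crit}.

In case (i), every row of $M$ is a linear relation among the $u_k$. If $n=d$, then $M=0$. If $n=d+1$, the relations are the multiples of one vector $w\ne0$, and symmetry gives $M=c\,ww'$. Suppose that $c<0$. The off-diagonal entries of $M$ are nonnegative, so $w_iw_k\le0$ for all $i\ne k$. A relation among unit vectors has at least two nonzero entries, so $w$ has exactly two, of opposite signs. Two centers then coincide, which is excluded. Hence $c\ge0$.

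In case (ii), take a unit vector $v$ orthogonal to all the centers. For $z\in\R^n$ and small $s\ge0$, put
\[
u_i(s)=\sqrt{1-sz_i^2}\;u_i+\sqrt{s}\,z_iv .
\]
By \eqref{eq:dA} and the continuity of $M$,
\[
\lim_{s\downarrow0}\frac{d}{ds}A(u(s))=\sum_{i<k}M_{ik}\Big(z_iz_k-\tfrac12\rho_{ik}(z_i^2+z_k^2)\Big)=\tfrac12\,z'Mz .
\]
Local optimality makes this limit nonnegative. \hfill$\square$

\medskip
\noindent\textbf{Proof of Proposition \ref{prop:rigid}}

Fix $\theta$ in the dense set, and let $p(\varepsilon,s)$ be the integral of $h(\varepsilon,\cdot)$ over the hyperplane $\ip{x}{\theta}=s$. By Pr\'ekopa's theorem, $p$ is log-concave. Let $J$ be the interior of the support of $p(0,\cdot)$. Since $g$ is positive on both sides of zero, the points $(0,s)$ with $s\in J$ are interior to the support of $p$. Near these points $p$ is positive and continuous, and $F_\theta$ is $C^1$.

For $\alpha\in(0,1)$, define the quantile $q_\varepsilon(\alpha)$ by $F_\theta(\varepsilon,q_\varepsilon(\alpha))=\alpha g(\varepsilon)$. Its derivative in $\alpha$ is $q_\varepsilon'=g(\varepsilon)/p(\varepsilon,q_\varepsilon)$. The substitution $s=(q_\varepsilon+q_{-\varepsilon})/2$ and log-concavity give
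\begin{align*}
g(0)&\ge\int_0^1\sqrt{p(\varepsilon,q_\varepsilon)\,p(-\varepsilon,q_{-\varepsilon})}\;\frac{q_\varepsilon'+q_{-\varepsilon}'}{2}\,d\alpha\\
&=\sqrt{g(\varepsilon)g(-\varepsilon)}\left(1+\int_0^1\frac{\big(\sqrt{q_\varepsilon'}-\sqrt{q_{-\varepsilon}'}\big)^2}{2\sqrt{q_\varepsilon'q_{-\varepsilon}'}}\,d\alpha\right).
\end{align*}
The last integral is therefore $o(\varepsilon^2)$.

Let $0<\alpha_1<\alpha_2<1$. For small $\varepsilon$ and $\alpha\in[\alpha_1,\alpha_2]$, the quantiles stay in a compact subset of $J$, so $q'_{\pm\varepsilon}$ are bounded away from zero and infinity. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:quant}
(q_\varepsilon-q_{-\varepsilon})(\alpha_2)-(q_\varepsilon-q_{-\varepsilon})(\alpha_1)=o(\varepsilon).
\end{equation}
On the other hand, since $g'(0)=0$, implicit differentiation gives
\[
\frac{\partial q_\varepsilon(\alpha)}{\partial\varepsilon}\Big|_{\varepsilon=0}=-\frac{\mu\{x:\ip{x}{\theta}\le q_0(\alpha)\}}{p(0,q_0(\alpha))}.
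\]
By \eqref{eq:quant}, this derivative is a constant $\kappa$ that does not depend on $\alpha$. Thus $\mu\{x:\ip{x}{\theta}\le s\}=-\kappa\,p(0,s)$ for $s\in J$, and both sides vanish outside the closure of $J$. Integrating by parts, for every real $\tau$,
\[
\int e^{\mathrm{i}\tau\ip{x}{\theta}}\,d\mu(x)=\mathrm{i}\tau\kappa\int e^{\mathrm{i}\tau\ip{x}{\theta}}h(0,x)\,dx .
\]
Differentiation at $\tau=0$ shows that $\kappa=\ip{\zeta}{\theta}$, where $\zeta=g(0)^{-1}\int x\,d\mu$. The Fourier transforms of $\mu$ and $-\partial_\zeta h(0,\cdot)$ are continuous and agree on a dense set, so they are equal. \hfill$\square$

\medskip
\noindent\textbf{Proof of Proposition \ref{prop:exch}}

We use the notation of Section \ref{sub:cyl}. The set $Z\cap K(a,b)$ is bounded, because by \eqref{eq:e} the constraints $i$ and $j$ cut off the two ends of the cylinder.

If $M_{ik}>0$ with $k\ne i$, general position provides a point of $F_i\cap F_k\cap B$ at which all other constraints are strict. This point lies in the open set $Z$. Hence $Z$ meets the interior of $K$, and both $F_i\cap Z$ and $F_k\cap Z$ have positive $\HH^{d-1}$-measure. In particular, the numbers
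\[
f_i=\HH^{d-1}(F_i\cap B),\qquad f_j=\HH^{d-1}(F_j\cap B)
\]
are positive.

\emph{Step 1: the Hessian.} The derivative $\partial_a\Phi$ is the area of the face of $Z\cap K(a,b)$ on which $\ip{x}{u_i}=t_i+a$. Translating this face by $-ae$, which preserves $Z$, we obtain
\begin{equation}\label{eq:Phia}
\begin{split}
\partial_a\Phi(a,b)=\HH^{d-1}\big\{y\in B\cap H_i:\ &\ip{y}{u_j}\le t_j+a+b,\\
&\ip{y}{u_k}\le t_k-a\ip{e}{u_k}\ \text{ for } k\ne i,j\big\}.
\end{split}
\end{equation}
The derivative of $\HH^{d-1}(F_i\cap B)$ with respect to $t_k$, for $k\ne i$, is the continuous function $M_{ik}$. Hence the right side of \eqref{eq:Phia} is $C^1$ near the origin. At the origin,
\[
\partial_a\Phi=f_i,\qquad\partial_b\partial_a\Phi=M_{ij},\qquad
\partial_a^2\Phi=-\sum_{k\ne i}M_{ik}\ip{e}{u_k}=M_{ii},
\]
where the last equality is \eqref{eq:crit} paired with $e$. By \eqref{eq:Z}, the same computation applies with $i$ and $j$ exchanged. Thus $\Phi$ is $C^2$ near the origin, where its gradient is $(f_i,f_j)$ and its Hessian is \eqref{eq:hess}.

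\emph{Step 2: equality to second order.} Let $h(\varepsilon,\cdot)$ be the indicator of $Z\cap K(\varepsilon f_j,-\varepsilon f_i)$. This function is log-concave in $(\varepsilon,x)$, so $g(\varepsilon)=\Phi(\varepsilon f_j,-\varepsilon f_i)$ is log-concave. As $g'(0)=0$, it follows that $g''(0)\le0$.

Let $z\in\R^n$ have entries $z_i=f_j$, $z_j=-f_i$ and zero elsewhere. By Step 1, $g''(0)=z'Mz$. Since $M$ is positive semidefinite, we conclude that
\begin{equation}\label{eq:null}
Mz=0\qquad\text{and}\qquad g(\varepsilon)=g(0)+o(\varepsilon^2).
\end{equation}
We apply Proposition \ref{prop:rigid} with the measure
\[
\mu=f_j\,\HH^{d-1}|_{F_i\cap B}-f_i\,\HH^{d-1}|_{F_j\cap B},
\]
which has total mass zero. If $\theta$ is parallel to neither $u_i$ nor $u_j$, then $\partial_\varepsilon F_\theta$ is the corresponding combination of the areas of the two moving faces within the half-space $\ip{x}{\theta}\le s$. It is jointly continuous by dominated convergence.

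Hence $\mu=-\partial_\zeta\one_{Z\cap K}$ for some $\zeta$. By the divergence theorem, the right side is $\ip{\zeta}{\nu}\HH^{d-1}$ on the boundary of $Z\cap K$, where $\nu$ is the outer normal. Therefore
\begin{equation}\label{eq:zeta}
\ip{\zeta}{u_i}=f_j,\qquad\ip{\zeta}{u_j}=-f_i,
\end{equation}
and $\ip{\zeta}{\nu}=0$ almost everywhere on the rest of that boundary.

\emph{Step 3: the direction of $\zeta$.} We claim that $\partial Z$ meets the interior of $K$. Otherwise this interior, which is connected and meets $Z$, lies in $Z$. Then $K$ is bounded, and \eqref{R} implies that $n=d+1$ and that $K$ is a simplex. By \eqref{eq:Z}, its facets $F_i$ and $F_j$ lie in the closed unit ball. Together they contain all the vertices, so $K$ lies in that ball and $A(u)=0$, contrary to the hypothesis.

Thus the boundary of $Z\cap K$ contains a nonempty relatively open part of $\partial Z$. The cross-section of $Z$ is an ellipsoid of dimension $d-1\ge2$, so the normals on this part span $e^\perp$. It follows that $\zeta=ce$, and \eqref{eq:zeta} gives $c=f_j=f_i>0$. By \eqref{eq:null}, the $i$-th and $j$-th columns of $M$ are equal.

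Finally, if $k\notin\{i,j\}$ and $M_{ik}>0$, then $F_k\cap Z$ has positive area. Hence $\ip{\zeta}{u_k}=0$, which means that $\rho_{ik}=\rho_{jk}$. \hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:caps}}

Assume first that the centers are distinct, and that $u$ is neither a packing nor a covering. Under either hypothesis of the theorem, Proposition \ref{prop:var} shows that $u$ is critical and $M$ is positive semidefinite. Join two indices $i\ne k$ by an edge when $M_{ik}>0$.

The interiors of caps $i$ and $k$ meet exactly when $2t^2<1+\rho_{ik}$. In that case the point $x=t(u_i+u_k)/(1+\rho_{ik})$ belongs to $H_i\cap H_k\cap B$. Consequently, $\{i,k\}$ is an edge whenever
\begin{equation}\label{eq:edge}
2t^2<1+\rho_{ik}\qquad\text{and}\qquad\rho_{il}+\rho_{kl}<1+\rho_{ik}\quad\text{for all } l\ne i,k,
\end{equation}
because all other constraints are then strict at $x$. A pair with the largest inner product satisfies \eqref{eq:edge}, so the graph has an edge.

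Let $I$ be a connected component containing an edge. By Proposition \ref{prop:exch}, all columns of $M$ indexed by $I$ are equal. By symmetry, all entries of the block $I\times I$ equal one positive number, and the remaining entries of these rows vanish. Equation \eqref{eq:crit} now gives $\sum_{i\in I}u_i=0$.

Every pair in $I$ is an edge, so Proposition \ref{prop:exch} gives $\rho_{ik}=\rho_{jk}$ for all distinct $i,j,k\in I$. The inner products of distinct centers in $I$ therefore have a common value, which must be $-1/(|I|-1)$. The caps in $I$ overlap, since $H_i\cap H_k$ meets $B$, and hence $2t^2<1$.

Suppose that some index lies outside $I$, and choose $i\in I$ and $k\notin I$ with $\rho_{ik}$ as large as possible. Since the centers in $I$ sum to zero, $\rho_{ik}\ge0$, and the first condition in \eqref{eq:edge} holds. For any other index $l$, one of $\rho_{il}$ and $\rho_{kl}$ is at most $\rho_{ik}$ and the other is less than one. So $\{i,k\}$ is an edge, a contradiction. Hence $u$ is a regular simplex.

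It remains to consider a locally optimal $u$ with a repeated center and $A(u)>0$. Moving coincident centers together shows that its distinct centers form a locally optimal configuration, which also satisfies \eqref{R}. They are therefore a packing, possibly of a single cap, or a regular simplex.

In both cases each of the distinct caps has a boundary point outside all the others. For a packing this holds because two caps share at most one point. For a simplex, follow a shortest arc from an uncovered point to its nearest center. The arc enters that cap at such a boundary point, and symmetry gives one for every cap.

Now move one copy of a repeated cap slightly towards such a point. The copy covers new area and none is lost, which contradicts local optimality. \hfill$\square$

\medskip
\noindent\textbf{Proof of Proposition \ref{prop:unequal}}

Here $K$ is a simplex and any $d$ centers are linearly independent, so $u$ is in general position. The linear relation $w$ among the centers can be taken with positive entries. As in the proof of Proposition \ref{prop:var}, $M=c\,ww'$. A $(d-2)$-dimensional face of $K$ meets $B$, so $c>0$ and all entries of $M$ are positive. Proposition \ref{prop:exch} gives $\ip{u_i-u_j}{u_k}=0$ for every $k\notin\{i,j\}$. \hfill$\square$

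\medskip
\noindent\textbf{Proof of Proposition \ref{prop:global}}

(i) Let $a(t)$ be the minimum of $A$ at the common height $t$, and let $a^*(t)$ be the value at $u^*$. Both functions are continuous and nondecreasing, and $a(t)>0$ for $t$ close to one.

If $a(t)>0$, Theorem \ref{thm:caps} shows that a minimizer is a regular simplex or a packing. Since $|\sum_iu_i|^2\ge0$, every configuration has a pair with $\rho_{ik}\ge-1/(n-1)$. Hence $u^*$ is a packing whenever some configuration is one. In either case $a(t)=a^*(t)$.

If $a$ has a zero, let $t_0$ be the largest. Letting $t\downarrow t_0$ gives $a^*(t_0)=0$, so $a^*(t)=0$ for all $t\le t_0$. Thus $a=a^*$ everywhere.

All three types of configuration in Theorem \ref{thm:caps} are now global minima. If $u^*$ is neither a packing nor a covering, the largest covered area is smaller than both the sum of the areas of the caps and the area of $S$. Only the third type can then occur.

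(ii) Write $X=RV$, where $R\ge0$, $V$ is uniform on $S$, and the two are independent. For $s>0$, condition on $R$. If $R\le s$, both probabilities are one, and otherwise (i) applies with $t=s/R$. The case $s=0$ follows by right-continuity. For $s<0$ the right side is zero, because $\sum_iu_i^*=0$. \hfill$\square$

\section*{Appendix B}

\noindent\textbf{Proof of Theorem \ref{thm:gauss}}

Let $\varphi$ be the standard Gaussian density on $\R^d$. The function $\psi'$ is locally Lipschitz and grows at most exponentially, which justifies the integrations below.

A local maximum has distinct centers. Indeed, moving one copy of a repeated center to a new point of $S$ never decreases $\max_i\ip{x}{u_i}$, and increases it on an open set. We may therefore assume that the centers are distinct.

\emph{Step 1: the matrix $M$.} Let
\[
N_i=\{x:\ip{x}{u_k-u_i}\le0\ \text{for all } k\},\qquad \omega_i(x)=\varphi(x)\,\psi'(\ip{x}{u_i}).
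\]
The cone $N_i$ contains $u_i$ in its interior. In this appendix we define
\[
M_{ik}=\frac{1}{|u_i-u_k|}\int_{N_i\cap N_k}\omega_i\,d\HH^{d-1}\quad(i\ne k),\qquad M_{ii}=-\sum_{k\ne i}M_{ik}\rho_{ik}.
\]
This matrix is symmetric. For fixed $i$ the hyperplanes $(u_k-u_i)^\perp$ are distinct, because no three centers are collinear. Hence $M$ is continuous in $u$, and also under parallel displacements of these hyperplanes.

Let $P_i$ be the orthogonal projection onto $u_i^\perp$. Then $P_i\nabla\omega_i=-\omega_iP_ix$. By the divergence theorem, the gradient of $-\Psi$ with respect to $u_i\in S$ is
\[
-\int_{N_i}\omega_i(x)\,P_ix\,dx=\sum_{k\ne i}M_{ik}(u_k-\rho_{ik}u_i).
\]
This has the form \eqref{eq:grad}. The last two paragraphs of the proof of Proposition \ref{prop:var} therefore apply to $-\Psi$. Under either hypothesis of the theorem, \eqref{eq:crit} holds and $M$ is positive semidefinite.

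\emph{Step 2: the auxiliary function.} Fix $i\ne j$ with $M_{ij}>0$, and define $e$ by \eqref{eq:e}. On $\R^d\times\R$, put
\[
\pi(x,s)=x+(s-\ip{x}{u_i})\,e,\qquad\omega(x,s)=\varphi(\pi(x,s))\,\psi'(s).
\]
The linear map $\pi$ has kernel $\R(e,0)$, and $\omega$ is log-concave and invariant under translation along this kernel. The point $\pi(x,s)$ is the point of the line $x+\R e$ whose inner product with $u_i$ is $s$. Its mirror image in $e^\perp$ has the same norm, and it is the point of that line whose inner product with $u_j$ is $s$. Thus $\omega$ is unchanged when $i$ and $j$ are exchanged.

Let $L(a,b)$ be the set of pairs $(x,s)$ satisfying
\[
\ip{x}{u_i}\le s+a,\qquad\ip{x}{u_j}\le s+b,\qquad\ip{x}{u_k}\le s\quad(k\ne i,j),
\]
and let $\Phi(a,b)$ be the integral of $\omega$ over $L(a,b)$. The change of variables $(x,s)=(y+re,\ip{y}{u_i})$ has Jacobian of absolute value one, and it turns $\omega$ into $\omega_i(y)$. The first two constraints become $\ip{y}{u_j-u_i}-b\le r\le a$. Hence $\Phi$ is finite, and $\partial_a\Phi(a,b)$ is the integral of $\omega_i$ over
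\[
\big\{y:\ \ip{y}{u_j-u_i}\le a+b,\ \ \ip{y}{u_k-u_i}\le-a\ip{e}{u_k}\ \text{ for } k\ne i,j\big\}.
\]
Differentiating this integral at the origin and using \eqref{eq:crit}, we get
\[
\partial_b\partial_a\Phi=M_{ij},\qquad\partial_a^2\Phi=-\sum_{k\ne i}M_{ik}\ip{e}{u_k}=M_{ii}.
\]
By the symmetry of $\omega$, the function $\Phi$ is $C^2$ near the origin. There its Hessian is \eqref{eq:hess} and its gradient is $(f_i,f_j)$, where now $f_k=\int_{N_k}\omega_k\,dx>0$.

\emph{Step 3: rigidity.} Let $h(\varepsilon,\cdot)=\omega\,\one_{L(\varepsilon f_j,-\varepsilon f_i)}$. This function is jointly log-concave, and the argument leading to \eqref{eq:null} applies without change. Let $L=L(0,0)$, and let $E_k$ be its facet with outer normal $(u_k,-1)/\sqrt2$. Every $E_k$ has positive area, since it is a graph over $N_k$.

The hypotheses of Proposition \ref{prop:rigid} hold for every $\theta$ not normal to $E_i$ or $E_j$, again by dominated convergence, with
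\[
\mu=\frac{\omega}{\sqrt2}\Big(f_j\,\HH^d|_{E_i}-f_i\,\HH^d|_{E_j}\Big).
\]
Hence, for some $\zeta\in\R^{d+1}$,
\[
\mu=-\one_L\,\partial_\zeta\omega+\frac{\omega}{\sqrt2}\sum_k\ip{\zeta}{(u_k,-1)}\,\HH^d|_{E_k}.
\]
Comparing the absolutely continuous parts gives $\partial_\zeta\omega=0$ in the interior of $L$. The function $\log\omega$ is strictly concave in every direction outside the kernel of $\pi$, so $\zeta=c\,(e,0)$.

Comparing the singular parts gives $c=f_j=f_i>0$ and $\ip{e}{u_k}=0$ for $k\notin\{i,j\}$. Together with \eqref{eq:null}, this shows that the $i$-th and $j$-th columns of $M$ are equal, and that $\rho_{ik}=\rho_{jk}$ for all $k\notin\{i,j\}$.

\emph{Step 4: conclusion.} The graph of pairs with $M_{ik}>0$ is connected. For $n=2$ this is clear. For $n\ge3$, split the indices into two nonempty groups, and choose $i$ and $k$ in different groups with $\rho_{ik}$ as large as possible. Then $\rho_{il}+\rho_{kl}<1+\rho_{ik}$ for every other index $l$. The point $u_i+u_k$ thus lies in $N_i\cap N_k$ with all other constraints strict, and $M_{ik}>0$.

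By Step 3, all columns of $M$ are equal, so all its entries equal one positive number. Equation \eqref{eq:crit} gives $\sum_iu_i=0$. Step 3 now applies to every pair, so the inner products of distinct centers have a common value, which must be $-1/(n-1)$. \hfill$\square$

\end{document}
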